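# Sorting with priced comparisons has a polynomial but sublinear competitive ratio

Claude

*Autonomous unpublished manuscript*

## Abstract

In sorting with priced information, posed by Charikar, Fagin, Guruswami, Kleinberg, Raghavan and Sahai in 2000, each comparison has its own known price. An algorithm is measured against the cheapest proof of the sorted order. For arbitrary prices, the best known bounds on the competitive ratio were $\Omega(\log n)$ and $O(n)$. We show that neither is the truth: the optimal randomized ratio is $\Omega(n^{1/5})$ and $O(n^{2/3}\log^{4/3}n)$. The lower bound uses only four prices. In particular, the recent logarithmic ratio for prices in $\{1,\infty\}$ cannot be extended to general prices.

## 1. Introduction

We are given a set $V$ of $n\ge2$ elements and a price $c(u,v)\in[0,\infty]$ for each unordered pair. There is a hidden linear order $v_1\prec\dots\prec v_n$, and comparing $u$ with $v$ costs $c(u,v)$. The cheapest proof of the order costs

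$$\mathrm{OPT}=\sum_{i=1}^{n-1}c(v_i,v_{i+1}),$$

which is promised to be finite. A randomized algorithm is *$R$-competitive* if, for every such order, it always outputs the order and has expected cost at most $R\cdot\mathrm{OPT}$. Let $\rho(n)$ be the best ratio achievable for all price functions on $n$ elements. Only comparisons are charged. Logarithms are base 2.

### Previous results

The problem is due to Charikar et al. [2].

**Lower bounds.** The best known lower bound was $\Omega(\log n)$, from unit prices. A frequently quoted $\Omega(n)$ bound [2, 6] concerns finding the maximum, whose cheapest proof can be much cheaper. Goswami and Jacob [4] and Jiang, Wang, Zhang and Zhang [9] pointed out that it does not transfer to sorting.

**Upper bounds.** For arbitrary prices the best known ratio was $O(n)$, by Gupta and Kumar [6]. Jiang et al. [9] obtained $\tilde O(n^{1-1/(2W)})$ when there are $W$ distinct prices. Goswami and Jacob [4] obtained $\tilde O(n^{3/4})$ for prices in $\{0,1,F,\infty\}$ with $F\ge n^{3/4}$.

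**Special cases.** Polylogarithmic ratios are known for metric prices [7] and bichromatic prices [5]. For prices in $\{1,\infty\}$, known as *generalized sorting*, Huang, Kannan and Khanna [8] obtained the ratio $\tilde O(\sqrt n)$. In 2026 Behnezhad and Ferrante [1] obtained $\tilde O(n^{1/3})$, Khanna, Putterman and Song [10] obtained $O(\log^4 n)$, and Daliri and Mackey [3] obtained the optimal $O(\log n)$.

### New results

**Theorem 1.** Let $h$ be a positive multiple of 4. There are prices in $\{0,1,h,\infty\}$ on at most $43h^5$ elements, and a distribution over orders with $\mathrm{OPT}\le 89h^3$, such that every algorithm spending at most $h^4/5000$ finds the order with probability less than $1/2$. Consequently
$$\rho(n)=\Omega(n^{1/5}).$$
This bound on the ratio also holds for algorithms that may err with probability $1/3$, and when all prices must be positive and finite.

**Theorem 2.** For arbitrary prices,
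$$\rho(n)=O(n^{2/3}\log^{4/3}n).$$

Thus a polylogarithmic ratio is impossible, and a polynomially sublinear ratio is always possible. We do not determine the exact exponent. The proof of Theorem 1 is self-contained. The proof of Theorem 2 uses one result of [3], stated in Section 3.

### Approach

Both proofs have parallels in the two-oracle trade-off of van der Hoog and Rutschmann [11] for sorting under partial information. Their algorithm uses one oracle to find an *approximate* chain structure, since the exact one is too costly, and uses the other oracle to merge and search in chains. Their lower bound hides each of many elements in one of many chains, so that a query to the first oracle is nearly useless unless it hits the right chain.

Our cheap and expensive comparisons are analogous to the two oracles. For the lower bound, prices create a new difficulty: whatever hides an element must itself have a cheap proof, and so must be hidden in turn. We resolve this with an instance whose two halves hide each other.

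## 2. The lower bound

Put
$$M=h^2,\qquad m=4(2h+1).$$

Informally, the instance contains long sorted chains called *servers*. Each is active in one of $M$ *slots*, and there are two ways to find that slot.

- Try the slots one at a time, at price 1 each.
- Find a *special* item that the server has borrowed from a pool of $2h+1$ items on the opposite side, at price $h$ per try.

Both cost about $h^2$, whereas each server contributes only $O(h)$ to OPT. A special item can also be identified by its absence from its own slot. We arrange that this requires finding *both* servers of that slot, which prevents a few discoveries from unravelling the instance.

### 2.1 Elements and prices

There are two *sides*, $L$ and $R$. Each has its own copy of the following elements.

- **Spine.** Elements $z_{g,i}$ for $g\in[M]$ and $i\in[3m+3]$, and elements $z_{M+1,i}$ for $i\in[2M+1]$. They are listed lexicographically.
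- **Servers.** There are $2M$ servers, numbered $1,\dots,2M$. Of these, $M$ have *type* 1 and $M$ have type 2. Server $s$ consists of elements $x^s_{g,j}$ for $g\in[M]$ and $0\le j\le m+1$, listed lexicographically.
- **Items.** Elements $y_{g,j}$ for $g\in[M]$ and $j\in[m]$.

We call $g\in[M]$ a *slot* of the side. The $m$ items of each slot are split into four *pools* of size $2h+1$.

Each server *owns* two pools of the **opposite** side, called its *entry pool* and its *return pool*. Specifically, the four pools of slot $g$ are owned by the $g$-th type-1 server and the $g$-th type-2 server of the opposite side, two each.

The following pairs have **price 0**:

- the two copies of $z_{1,1}$;
- consecutive elements of a spine, and consecutive elements of a server;
- within a side, the pairs $\{y_{g,j},z_{g,3j+1}\}$ and $\{x^s_{M,m+1},z_{M+1,s+1}\}$.

The following pairs within a side have **price 1**, for every server $s$ and slot $g$:

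- $\{x^s_{g,j},z_{g,i}\}$ for all $i$ and $j$;
- $\{x^s_{g,j},y_{g,j}\}$ for $j\in[m]$.

The pair $\{y,v\}$ has **price $h$** if $y$ lies in a pool owned by a server $s$, and $v$ is an element of $s$ or of the spine on the side of $s$.

All other pairs have price $\infty$. The number of elements is
$$2\bigl[M(3m+3)+(2M+1)+2M^2(m+2)+Mm\bigr]=32h^5+24h^4+64h^3+42h^2+2,$$
which is at most $43h^5$ because $h\ge4$.

### 2.2 The random order

Make the following choices independently and uniformly.

- For each side and each type, choose a bijection from the $M$ servers of that side and type to the slots of that side. Write $\pi(s)$ for the slot of server $s$.
- For each pool, choose a labelling that gives label 1 to $h$ items, label 2 to $h$ items, and label 0 to one item. The item labelled 0 is *special*.

For each side $\sigma$ we build a sequence $W_\sigma$. Start with its spine, and call the space between $z_{g,i}$ and $z_{g,i+1}$ *gap $(g,i)$*. For each server $s$ of this side, with type $\tau$ and slot $g=\pi(s)$, make these insertions.

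**(a)** In gap $(g,\tau)$, put the special item of the entry pool of $s$, followed by the elements of $s$ up to and including $x^s_{g,0}$.

**(b)** For each $j\in[m]$: if $y_{g,j}$ has label $\tau$, put $x^s_{g,j}$ followed by $y_{g,j}$ in gap $(g,3j)$. Otherwise put $x^s_{g,j}$ alone in gap $(g,3j+\tau)$.

**(c)** In gap $(M+1,s)$, put the special item of the return pool of $s$, followed by the elements of $s$ from $x^s_{g,m+1}$ onward.

Each gap receives at most one insertion. Each element appears exactly once in $W_L$ or $W_R$. Special items appear on the side opposite to their own, and all other elements appear on their own side.

**The hidden order is the reverse of $W_L$, followed by $W_R$.**

The table illustrates rule (b). Here $y=y_{g,j}$, and $x',x''$ are the elements with index $(g,j)$ of the type-1 and type-2 servers in slot $g$.

| label of $y$ | gap $(g,3j)$ | gap $(g,3j+1)$ | gap $(g,3j+2)$ |
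|---|---|---|---|
| 1 | $x',\ y$ | | $x''$ |
| 2 | $x'',\ y$ | $x'$ | |
| 0 | | $x'$ | $x''$ |

Comparisons at $x'$ do not distinguish label 0 from label 2. Comparisons at $x''$ do not distinguish label 0 from label 1.

**Lemma 3.** Every order in the distribution has $\mathrm{OPT}=4h^2(20h+9)\le89h^3$.

*Proof.* Two spine elements that are adjacent in the order have price 0. For a fixed server, the consecutive pairs across its gap in (a) cost $2h+1$. Each of its $m$ gaps in (b) costs 2. Its gap in (c) costs $2h$. The sum is $4h+1+2m=20h+9$, and there are $4M$ servers. ∎

**Lemma 4.**

1. Each comparison of price 0 has the same answer in all orders of the distribution.
2. Consider a comparison of price 1 involving $x^s_{g,j}$, where $s$ has type $\tau$. It has one fixed answer whenever $\pi(s)\ne g$. If $\pi(s)=g$, its answer is determined by the set of items of slot $g$ that have label $\tau$.
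3. Consider a comparison of price $h$ involving an item $y$ from a pool owned by $s$. It has one fixed answer whenever $y$ is not special. If $y$ is special, its answer is determined by $\pi(s)$.

*Proof.* The construction is symmetric under exchanging the sides and reversing the order. The two copies of $z_{1,1}$ always compare the same way. So in parts 1 and 2 we may assume that both elements belong to side $R$.

For part 1, the spine and each server appear in their listed order. The element $x^s_{M,m+1}$ always lies in gap $(M+1,s)$. The item $y_{g,j}$ lies in gap $(g,3j)$ or in $W_L$, so it always precedes $z_{g,3j+1}$.

For part 2, if $\pi(s)>g$ then $x^s_{g,j}$ lies in gap $(\pi(s),\tau)$. If $\pi(s)<g$ it lies in gap $(M+1,s)$. In both cases it follows every $z_{g,i}$ and every item of slot $g$, including the special ones.

Now let $\pi(s)=g$. For $j\in\{0,m+1\}$ the gap containing $x^s_{g,j}$ is fixed. For $j\in[m]$ it depends only on whether $y_{g,j}$ has label $\tau$. This settles comparisons with the spine. If $y_{g,j}$ has label $\tau$, it follows $x^s_{g,j}$. Otherwise it lies in gap $(g,3j)$ or in $W_L$, and so it precedes $x^s_{g,j}$, which lies in gap $(g,3j+\tau)$.

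For part 3, if $y$ is not special then the two compared elements lie on their own sides, which are different. If $y$ is special, rules (a) and (c) give its place relative to the spine and to the elements of $s$ in terms of $\pi(s)$ alone. ∎

### 2.3 A probing game

We pass to a game that gives the algorithm more information. A *position* is a triple (side, type, slot), so each position holds exactly one server. The player has two kinds of probes.

- A *server probe* $(s,g)$ costs 1 and asks whether $\pi(s)=g$. It names the server $s$ and the corresponding position.
- An *item probe* $y$ costs $h$ and asks whether $y$ is special.

A referee makes free announcements. To *locate* a server $s$ of type $\tau$, the referee announces $\pi(s)$ and then the set of items of that slot with label $\tau$. To *expose* a pool, the referee announces its special item.

A position is *vacant* until its server is located. A probe that names a located server, a non-vacant position or an item of an exposed pool has a known answer. We assume the player makes no such probes.

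After each probe, the referee applies (G1) and then applies the other rules until none applies. Rules are applied one at a time, in an order determined by the transcript. Nothing is located or exposed twice.

- **(G1)** A successful server probe locates the server. A successful item probe exposes the pool.
- **(G2)** If an unlocated server has been named in $M/8$ failed probes, it is located. If a vacant position has been named in $M/8$ failed probes, its server is identified and located. If a pool has received $h/2$ failed probes, it is exposed.
- **(G3)** When both servers of a slot have been located, the slot *opens* and its four pools are exposed.
- **(G4)** The owner of an exposed pool is located.

As soon as $M/16$ servers have been located in total, the game stops and the player wins. Otherwise the player eventually outputs an order, and wins if it is correct.

By Lemma 4, the player can simulate any sorting algorithm at no greater cost. Comparisons of price 0 need no probe. A comparison of price 1 or $h$ is determined by the corresponding probe together with the announcements. It therefore suffices to bound the probability of winning. By averaging over the player's coins, we may assume the player is deterministic.

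**Lemma 5.** Condition on any transcript in which fewer than $M/16$ servers have been located.

1. For each unlocated server $s$ and each slot $g$, we have $\Pr[\pi(s)=g]\le2/M$. This also holds between two applications of the referee's rules.
2. If the next step is an item probe, it succeeds with probability at most $2/h$.

*Proof.* Each answer or announcement is the value of a function of a single bijection or a single pool labelling. (An announced set of items counts as four announcements, one per pool.) The function is determined by the earlier transcript. By induction, the bijections and labellings remain independent given the transcript, and each is uniform on its consistent values.

For part 1, consider the bijection containing $s$. It matches $N>15M/16$ unlocated servers to $N$ vacant positions, and is uniform among the matchings that avoid all failed probes. By (G2), each of these servers and positions has been named in at most $M/8$ failed probes.

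Take a consistent matching $\mu$ with $\mu(s)=g$. There are at least $N-1-M/4$ other unlocated servers $s'$ for which neither $(s,\mu(s'))$ nor $(s',g)$ is a failed probe. Swapping the slots of $s$ and $s'$ gives a consistent matching $\mu'$ with $\mu'(s)\ne g$. The pair $(\mu,s')$ can be recovered from $\mu'$, because $s'$ is the server that $\mu'$ sends to $g$. Hence
$$\Pr[\pi(s)=g]\le\frac1{N-M/4}\le\frac2M.$$

For part 2, the probed pool is unexposed. So fewer than $h/2$ of its items have been probed, and its slot is not open. At most one of its two label classes of size $h$ has therefore been announced. By symmetry, the special item is uniform among the items that are neither already probed nor in an announced class. There are more than $(2h+1)-h-h/2>h/2$ such items. ∎

**Lemma 6.** If the player always spends at most $B$, the expected number of located servers is at most $66B/M$.

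*Proof.* Call a location *secondary* if it is made by (G4) for a pool exposed by (G3). Call all other locations *primary*. Let $P$ and $S$ be the numbers of primary and secondary locations. Let $Q_1$ and $Q_2$ be the numbers of server and item probes, so that $Q_1+hQ_2\le B$.

Each primary location is caused by a successful probe or an application of (G2), and each such event causes at most one primary location. By Lemma 5, the expected number of successful probes is at most
$$\frac{2}{M}\mathbb EQ_1+\frac2h\mathbb EQ_2.$$
Rule (G2) is applied at most $8Q_1/M$ times to servers, $8Q_1/M$ times to positions and $2Q_2/h$ times to pools. Since $M=h^2$,
$$\mathbb EP\le\frac{18\,\mathbb EQ_1+4h\,\mathbb EQ_2}{M}\le\frac{18B}{M}.$$

Let $T$ be the number of slots that open. Each location opens at most one slot.

Just before a secondary location, the transcript determines the server $s$ to be located, and fewer than $M/16$ slots contain a located server. The location opens a slot only if $\pi(s)$ is one of these. By Lemma 5, this has conditional probability at most $(M/16)(2/M)=1/8$. Summing over the steps of the game gives
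$$\mathbb ET\le\mathbb EP+\tfrac18\mathbb ES.$$

The four pools of a slot have only two owners, so $S\le2T$. Therefore $\mathbb ES\le2\,\mathbb EP+\frac14\mathbb ES$, which gives $\mathbb ES\le\frac83\mathbb EP$. Finally,
$$\mathbb E[P+S]\le\frac{11}3\cdot\frac{18B}M=\frac{66B}M.\qquad∎$$

### 2.4 Proof of Theorem 1

Let $B=h^4/5000=M^2/5000$. By Lemma 6 and Markov's inequality, the probability that $M/16$ servers are located is at most $1056/5000<1/4$.

If this does not happen, some server $s$ is still unlocated when the player outputs an order. A correct output determines $\pi(s)$, through the gap containing $x^s_{1,0}$. By Lemma 5 it is correct with conditional probability at most $2/M\le1/8$. So the player wins with probability less than $1/2$. With Lemma 3, this proves the first assertion.

Now take any algorithm that is correct with probability at least $2/3$ on every order. Stop it just before its cost would exceed $B$. The stopped algorithm succeeds with probability less than $1/2$ on our distribution, so the original spends more than $B$ with probability at least $1/6$. On some order its expected cost is therefore at least
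$$B/6=\Omega(h)\cdot\mathrm{OPT}.$$

For large $n$, take the largest multiple $h$ of 4 with $43h^5\le n$. Pad the instance to $n$ elements by extending the spine of side $R$ with pairs of price 0. This gives the ratio $\Omega(n^{1/5})$.

To make all prices positive and finite, replace 0 by $1/n$ and $\infty$ by $h^4$. On our distribution OPT grows by at most 1. An algorithm with budget $B$ still cannot use a formerly infinite pair, and no other pair has become cheaper. So the bound persists. ∎

## 3. The upper bound

We use cheap comparisons to partition $V$ into few sorted chains, and then merge the chains by binary search. Jiang et al. [9] also use a price threshold followed by a merge, but they learn the cheap partial order exactly. As in [11], the saving comes from settling for an approximate chain structure.

We use the following prediction theorem of Daliri and Mackey, which refines a result of Khanna, Putterman and Song [10].

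**Theorem A** ([3], procedure Predict; see its Sections 1, 2 and 7). There is a randomized procedure with the following guarantee. Given any simple graph on $N\ge2$ vertices with any hidden linear order, it compares $O(N\log N)$ edges in expectation. It then outputs a direction for every edge, and the expected number of wrong directions is $O(N\log N)$.

The output may contain cycles. The procedure does not require consecutive elements of the order to be adjacent in the graph. As stated in [3, Section 2], only their final recovery step uses that promise, and we do not use that step.

### 3.1 Reducing the number of errors

We need far fewer than $n$ wrong directions. Replacing each vertex by many copies achieves this.

**Lemma 7.** Let $H$ be any graph on $V$ and let $1\le k\le n$. With $O((n^2/k)\log^2n)$ expected comparisons of edges of $H$, one can direct all edges of $H$ with $O(k)$ wrong directions in expectation.

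*Proof.* Let $t=\lceil(n/k)\log n\rceil$. Form a graph on $V\times[t]$ that joins $(u,a)$ to $(v,b)$ whenever $uv\in E(H)$. Order its vertices lexicographically, using $\prec$ on the first coordinate. A comparison along any edge of this graph is answered by one comparison in $H$.

Apply Theorem A with $N=tn$. As $\log N=O(\log n)$, the expected numbers of comparisons and of wrong directions are both $O(tn\log n)=O((n^2/k)\log^2n)$.

Direct each edge of $H$ by a majority vote of its $t^2$ copies, breaking ties arbitrarily. A wrongly directed edge has at least $t^2/2$ wrongly directed copies. So the expected number of wrong edges is $O(n\log n/t)=O(k)$. ∎

### 3.2 An approximate chain decomposition

**Lemma 8.** Given $B>0$ and $1\le k\le n$, one can partition $V$ into correctly sorted chains at expected cost $O(B(n/k)^2\log^2n)$. If $\mathrm{OPT}\le B$, the expected number of chains is $O(k)$.

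*Proof.* Let $H$ consist of the pairs of price at most $B/k$. Direct its edges by Lemma 7, and let $w$ be the number of wrong directions.

Choose a largest set $F$ of these arcs in which every vertex has in-degree and out-degree at most 1. This is a bipartite matching problem and needs no comparisons. Compare all arcs of $F$, of which there are at most $n$, and discard the wrong ones. The remaining arcs agree with $\prec$, so they contain no cycle. They therefore partition $V$ into correctly sorted paths, where an isolated vertex counts as a path.

We made $O((n^2/k)\log^2n)$ comparisons in expectation, each of price at most $B/k$. This gives the cost bound.

Suppose $\mathrm{OPT}\le B$. Then at most $k$ of the $n-1$ consecutive pairs of $\prec$ lie outside $H$, and at most $w$ of the others are wrongly directed. The rest form a feasible choice for $F$, so $|F|\ge n-1-k-w$. At most $w$ arcs are discarded. Hence there are at most $1+k+2w$ paths, and $\mathbb Ew=O(k)$. ∎

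### 3.3 Merging chains under arbitrary prices

Jiang et al. [9] showed that $b$ sorted chains can be merged with ratio $O(b\operatorname{polylog}n)$. We include a proof with an explicit bound.

**Lemma 9.** Given a partition of $V$ into $b$ sorted chains, a deterministic algorithm sorts $V$ at cost at most $12D\cdot\mathrm{OPT}$, where $D=b\lceil\log(n+1)\rceil$.

*Proof.* Round each positive finite price up to a power of two, and call the result the *level* of the pair. Pairs of price 0 have level 0.

A *scan* of level $\lambda$ by an element $v$ determines which elements joined to $v$ at level $\lambda$ precede $v$. Within each chain these neighbours form a sorted list, so one binary search per chain suffices. The scan costs at most $\lambda D$.

Each element scans the levels occurring in the instance in increasing order, each at most once. Let $\mathrm{next}(v)$ be its least unscanned level, or $\infty$ if there is none.

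Let $U$ be the set of elements not yet output. Call $v\in U$ a *candidate* if its own scans have found no element of $U$ preceding it. The algorithm repeats the following round until $U$ is empty:

> While there are at least two candidates, let a candidate $v$ with the least value of $\mathrm{next}(v)$ scan that level. Then output the remaining candidate and remove it from $U$.

The minimum of $U$ is always a candidate. So each round outputs this minimum, and $U$ is always a suffix of the order.

For $v\ne v_1$, let $p(v)$ be the level of the pair formed by $v$ and its immediate predecessor. If $v$ is a candidate other than $\min U$, that predecessor lies in $U$, so $v$ has not yet scanned level $p(v)$. Thus
$$\mathrm{next}(v)\le p(v)<\infty.\tag{1}$$
In particular the required scan always exists, and the algorithm terminates.

Call a scan *ordinary* if it is made by an element other than the current $\min U$. By (1) and a geometric sum, the levels of all ordinary scans add up to at most
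$$\sum_{v\ne v_1}2p(v)\le4\,\mathrm{OPT}.$$

Now consider a round in which $\min U$ makes a scan, and let $\lambda$ be the last level it scans in that round. The levels of its scans in this round add up to at most $2\lambda$. When it scanned $\lambda$, some other candidate $u$ had $\mathrm{next}(u)\ge\lambda$. This $u$ stops being a candidate before the round ends, which can happen only through a scan of its own. So the same round contains an ordinary scan of level at least $\lambda$.

The levels of the non-ordinary scans therefore add up to at most $8\,\mathrm{OPT}$. The total cost is at most $12D\cdot\mathrm{OPT}$. ∎

### 3.4 Proof of Theorem 2

Let $k=\lceil n^{2/3}\log^{1/3}n\rceil$, which is at most $n$. An *attempt with guess $B$* runs the algorithm of Lemma 8 and then that of Lemma 9. Its output is correct for every $B$. If $B\ge\mathrm{OPT}$, its expected cost is
$$O\!\left(B\,\frac{n^2\log^2n}{k^2}+k\log n\cdot\mathrm{OPT}\right)\le RB$$
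for a fixed $R=O(n^{2/3}\log^{4/3}n)$.

It remains to guess OPT. First compare all pairs of price 0. If their answers contain a directed Hamiltonian path, output it. Otherwise $\mathrm{OPT}\ge B_0$, where $B_0$ is the smallest positive price.

For $j=0,1,2,\dots$, run an attempt with guess $B_j=2^jB_0$ and fresh randomness. Abort it just before its cost would exceed $4RB_j$. Stop at the first attempt that finishes.

Let $j^*$ be the first index with $B_{j^*}\ge\mathrm{OPT}$, so $B_{j^*}\le2\,\mathrm{OPT}$. By Markov's inequality, each attempt with $j\ge j^*$ is aborted with probability at most $1/4$. The expected total cost is at most
$$4R\Bigl(\sum_{j<j^*}B_j+\sum_{i\ge0}4^{-i}2^iB_{j^*}\Bigr)\le12RB_{j^*}\le24R\cdot\mathrm{OPT}.\qquad∎$$

## References

1. S. Behnezhad and S. Ferrante. Generalized sorting via four-cycles. arXiv:2611.06745, 2026.
2. M. Charikar, R. Fagin, V. Guruswami, J. Kleinberg, P. Raghavan and A. Sahai. Query strategies for priced information. STOC 2000; *J. Comput. Syst. Sci.* 64:785–819, 2002.
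3. M. Daliri and L. Mackey. Optimal generalized sorting. arXiv:2612.06291, 2026.
4. M. Goswami and R. Jacob. On instance-optimal algorithms for a generalization of nuts and bolts and generalized sorting. APPROX 2024; arXiv:2211.04601.
5. M. Goswami and R. Jacob. An algorithm for bichromatic sorting with polylog competitive ratio. ITCS 2024; arXiv:2311.05773.
6. A. Gupta and A. Kumar. Sorting and selection with structured costs. FOCS 2001.
7. A. Gupta and A. Kumar. Where's the winner? Max-finding and sorting with metric costs. APPROX 2005.
8. Z. Huang, S. Kannan and S. Khanna. Algorithms for the generalized sorting problem. FOCS 2011.
9. S. H.-C. Jiang, W. Wang, Y. Zhang and Y. Zhang. Algorithms for the generalized poset sorting problem. ICALP 2024; arXiv:2304.01623.
10. Khanna, Putterman and Song. Work on generalized sorting, 2026, as cited in [3].
11. I. van der Hoog and D. Rutschmann. Tight bounds for sorting under partial information. FOCS 2024; arXiv:2404.08468.
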